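\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{definition}{Definition}
\newtheorem{main}{Theorem}

\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\cf}{cf}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\col}{Col}
\DeclareMathOperator{\ord}{Ord}
\DeclareMathOperator{\ns}{NS}
\newcommand{\p}{\mathcal P}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\rest}{{\restriction}}
\newcommand{\Ks}{\mathcal K^{\mathrm{sm}}}
\newcommand{\Kt}{\mathcal K^{\mathrm{top}}}

\title{Saturating the approachability ideal}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Starting from a huge cardinal, we construct a model in which Shelah's approachability ideal $I[\omega_2]$ is $\omega_3$-saturated, and a model in which $\ns_{\omega_2}\rest A$ is $\omega_3$-saturated for some stationary $A$. In both models, $\omega_2$ and $\omega_3$ have the super tree property. The construction works at the double successor of any regular cardinal.
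\end{abstract}

\section{Introduction}

Kunen \cite{Kunen} obtained a saturated ideal on $\omega_1$ by collapsing a huge cardinal, and variations of his method work at every successor of a regular cardinal \cite{Foreman}. The resulting ideals are induced by elementary embeddings. It is much harder to arrange that a naturally defined ideal is saturated. This can be done for $\ns_{\omega_1}$ \cite{FMS}, but Gitik and Shelah \cite{GS} ruled it out for the nonstationary ideal on any larger cardinal. Their question whether $\ns_{\omega_2}\rest\cof(\omega_1)$ can be saturated remains open, and the positive results near it involve a specially chosen parameter. Woodin showed that $\ns_{\omega_2}$ can be \emph{locally saturated}, meaning that its restriction to some stationary set is saturated, and Foreman and Komj\'ath \cite{FK} proved a similar theorem for a club guessing ideal. Eskew \cite{Eskew} obtained local saturation at all successor cardinals at once, with $\square_\kappa$ holding for every $\kappa$.

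There is another canonical normal ideal extending $\ns_{\omega_2}\rest\cof(\omega_1)$, namely Shelah's approachability ideal $I[\omega_2]$. Mitchell \cite{Mitchell2} showed that the two can coincide. However, the usual models with a saturated ideal on $\omega_2$ satisfy the weak square principle $\square^*_{\omega_1}$, which makes $I[\omega_2]$ improper and refutes the tree property at $\omega_2$. Cox and Eskew \cite{CE} proved that this is unavoidable when $2^\omega\leq\omega_2$, and that it is a feature of a general class of Kunen-style constructions. Eskew \cite{Eskew2} found further obstacles for forcing with side conditions. We show that the approachability ideal can nevertheless be saturated:

\begin{main}\label{mainap}
Suppose $\mu<\kappa<\lambda$, $\mu$ is regular, $\kappa$ and $\lambda$ are supercompact, and $\kappa$ is almost-huge with target $\lambda$. There is a forcing extension, preserving cardinals up to $\mu$, in which $\kappa=\mu^{++}$, $\lambda=\kappa^+$, both $\kappa$ and $\lambda$ have the super tree property, and $I[\kappa]$ is a proper $\kappa^+$-saturated ideal.
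\end{main}

The same forcing gives a counterpart to the theorem of \cite{Eskew} at the opposite extreme from square:

\begin{main}\label{mainns}
Under the same hypotheses, there is a forcing extension, preserving cardinals up to $\mu$, in which $\kappa=\mu^{++}$, $\lambda=\kappa^+$, both $\kappa$ and $\lambda$ have the super tree property, and $\ns_\kappa$ is locally saturated.
\end{main}

If $\theta$ is huge, then there is an unbounded $X\subseteq\theta$ such that $\alpha$ is almost-huge with target $\beta$ for all $\alpha<\beta$ in $X$. Hence the hypotheses hold in $V_\theta$. Foreman and Magidor \cite{FM} asked whether a saturated normal ideal on $\omega_2$ can contain $I[\omega_2]$, and Theorem \ref{mainap} shows that it can even be equal to it. Both theorems also bear on the question of \cite{CE,Eskew2} about the tree property, which they show to be compatible with the saturation of natural ideals. We do not settle the question of Gitik and Shelah.

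In a Kunen-style construction, the $\kappa$-c.c.\ part of the forcing contains small copies of the collapse that will be performed above $\kappa$. These copies supply master conditions, but they also create special trees. We follow Mitchell \cite{Mitchell1} in placing each collapse over some Cohen sets. The copies are indexed by sets of ordinals $x$, and the one indexed by $x$ sees only the Cohen sets in $x$. The main difficulty is to combine infinitely many of them. An ordinary product would add, modulo small sets, a collapse over the few Cohen sets that they have in common. We avoid this by letting a condition use additional Cohen sets to choose its entries, provided that the choice is trivial along each chain of indices.

Several other ingredients are adapted from earlier work. Absorbing an iteration into a product of names is Shioya's approach \cite{Shioya}. Our branch arguments descend from those of Silver (see \cite{Mitchell1}), Hamkins \cite{Hamkins} and Unger \cite{Unger}. Approachability is controlled by the placement of collapses in \cite{Eight}. The club shooting in the last section follows Woodin's method as presented in \cite{FK,Eskew}, together with Usuba's idea from \cite{Eskew} of adding the stationary set generically.

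Section \ref{prelim} collects background material. In Section \ref{collapse} we define the forcing and construct generic conditions for it. In Section \ref{ambient} we analyze its quotients and extend embeddings through it. Theorems \ref{mainap} and \ref{mainns} are proved in Sections \ref{apsection} and \ref{nssection}, by passing to suitable submodels.

\section{Preliminaries}\label{prelim}

\subsection{Forcing and branches}
A poset is \emph{$\kappa$-closed} if descending sequences of length ${<}\kappa$ have lower bounds. An order-preserving map $\pi$ that preserves the top element is a \emph{projection} if whenever $q\leq\pi(p)$, there is $p'\leq p$ with $\pi(p')\leq q$. We use Easton's Lemma in the following form. If $\mathbb P$ is $\kappa$-c.c.\ and $\mathbb U$ is $\kappa$-closed, then $\mathbb P$ remains $\kappa$-c.c.\ after forcing with $\mathbb U$. Moreover, for each $\mathbb P\times\mathbb U$-name for a sequence of fewer than $\kappa$ ordinals, densely many $\tau\in\mathbb U$ \emph{reduce} it, in the sense that $(1,\tau)$ forces it to equal some $\mathbb P$-name.

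Let $\theta\leq\chi$ with $\theta$ regular. A \emph{$\theta$-thin family} is a sequence $\la T_a:a\in\mathcal A\ra$, where $\mathcal A$ is cofinal in $[\chi]^{<\theta}$, $T_a\subseteq\p(a)$, and $|T_a|<\theta$. A \emph{branch} through it is a set $b\subseteq\chi$ with $b\cap a\in T_a$ for all $a\in\mathcal A$. A list $\la d_a:a\in[\chi]^{<\theta}\ra$ with $d_a\subseteq a$ is \emph{thin} if the sets $T_a=\{d_{a'}\cap a:a'\supseteq a\}$ form a $\theta$-thin family. The \emph{super tree property} at $\theta$ says that for every $\chi$ and every thin list, there is $b$ such that $\{a:b\cap a=d_a\}$ is stationary. It implies the tree property; see \cite{Weiss}.

\begin{definition}
A poset $\mathbb R$ is \emph{$(\mu,\theta)$-splitting} if for every $p\in\mathbb R$ and every dense $E\subseteq(\mathbb R\rest p)^2$, there are $E_0\subseteq E$ of size ${\leq}\mu$ and conditions $\la p_\alpha:\alpha<\theta\ra$ below $p$ such that $(p_\alpha,p_\beta)$ extends a member of $E_0$ whenever $\alpha\neq\beta$.
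\end{definition}

\begin{lemma}\label{branch}
Suppose $\mu<\theta$, and either $\mathbb R^2$ is $\theta$-c.c.\ or $\mathbb R$ is $(\mu,\theta)$-splitting. Then $\mathbb R$ adds no new branch through a $\theta$-thin family.
\end{lemma}

\begin{proof}
Suppose $p$ forces that $\dot b$ is a new branch. The set $E$ of pairs below $p$ that give opposite answers to some question ``$\zeta\in\dot b$'' is dense in $(\mathbb R\rest p)^2$.

In the first case, choose an increasing sequence $\la a_i:i<\theta\ra$ in $\mathcal A$ and pairs in $E$ such that the two members of the $i$th pair force the same value for $\dot b\cap a_i$ and disagree at a point of $a_{i+1}$. These pairs form an antichain in $\mathbb R^2$.

In the second case, take $E_0$ and the $p_\alpha$, and let $a\in\mathcal A$ contain a point of disagreement for each pair in $E_0$. Extending each $p_\alpha$ to decide $\dot b\cap a$ yields $\theta$ distinct members of $T_a$.
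\end{proof}

\subsection{Ideals and embeddings}
A set $S\subseteq\kappa$ belongs to $I[\kappa]$ if there are a sequence $\la a_\xi:\xi<\kappa\ra$ of bounded subsets of $\kappa$ and a club $C$ such that each $\delta\in S\cap C$ has a cofinal subset of order type $\cf(\delta)$ whose proper initial segments all lie in $\{a_\xi:\xi<\delta\}$. Shelah \cite{Shelah} proved that if $\nu$ is regular, then $I[\nu^+]$ is a possibly improper normal ideal containing $\nu^+\cap\cof({<}\nu)$.

\begin{lemma}\label{induced}
Suppose that a $\lambda$-c.c.\ forcing over $W$ adds a $W$-normal ultrafilter $\dot U$ on $\kappa$. Then $I=\{Y\subseteq\kappa:\ \Vdash Y\notin\dot U\}$ is a proper normal $\lambda$-saturated ideal in $W$.
\end{lemma}

\begin{proof}
Normality is inherited from $\dot U$, and $Y\mapsto\|Y\in\dot U\|$ sends antichains of $\p(\kappa)/I$ to antichains of the same size.
\end{proof}

If $\kappa$ is almost-huge with target $\lambda$, then $\lambda$ is inaccessible, and there is an elementary $j:V\to M$ with critical point $\kappa$ such that $j(\kappa)=\lambda$, $M^{<\lambda}\subseteq M$, and $j(\lambda)=\sup j[\lambda]<\lambda^+$; see \cite[Section 2.2]{Eskew}. We fix such a map and call it \emph{the almost-huge embedding}.

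\section{A collapse indexed by sets of ordinals}\label{collapse}

Let $\bar V$ satisfy the hypotheses of Theorem \ref{mainap}. Fix an inaccessible $\nu$ between $\mu$ and $\kappa$, and let $V$ be an extension of $\bar V$ by $\col(\mu,{<}\nu)$. In $V$ we have $\mu^{<\mu}=\mu$ and $\nu=\mu^+$. All the large cardinal embeddings that we use in $V$ are extensions of embeddings definable in $\bar V$. The purpose of this preparation is the following property:
\begin{equation}\label{cover}
\parbox{0.85\textwidth}{Every subset of $\bar V$ of size ${\leq}\mu$ is contained in some $z\in\bar V$ such that $\p(z)^{\bar V}$ has size ${\leq}\mu$ in $V$.}
\end{equation}

\subsection{Terms}
Fix a set of ordinals $u\in\bar V$ with $\nu\subseteq u$. For $x\subseteq u$, a \emph{coordinate over $x$} is an element of $x\times\nu$. Let $\mathbb C(x)$ be the ${<}\mu$-support product of copies of ${}^{<\mu}\mu$ indexed by these coordinates. It is $\mu$-closed and $\nu$-c.c. Let $c$ be $\mathbb C(u)$-generic, let $c_\beta:\mu\to\mu$ be its component at the coordinate $\beta$, and let $c\rest x$ be its part over $x$. Any subset of $V$ of size ${\leq}\mu$ in $V[c]$ lies in $V[\la c_\beta:\beta\in a\ra]$ for some set $a\in V$ of at most $\mu$ coordinates. We say that it is \emph{determined by $a$}.

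For a set of ordinals $x$, let $\delta_x=\min(\ord\setminus x)$. A \emph{piece} is a set $x\subseteq u$ in $\bar V$ which is not an ordinal, and whose \emph{height} $\delta_x$ is a regular cardinal ${\geq}\nu$. For a piece $x$, put
\[x^*=x\cup\big(u\cap(|x|+1)\big).\]
A \emph{position} is a pair $(x,\xi)$, where $x$ is a piece and $\xi<\delta_x$. Each position has a nonempty set of \emph{instructions}, to be specified in Section \ref{ambient}. For now we assume only that the number of instructions at $(x,\xi)$ is less than every inaccessible above $|x|$.

Write $x\sqsubseteq y$ when $x$ is an initial segment of $y$, and let $x\wedge y$ be the longest common initial segment of $x$ and $y$. For $y\subseteq u$ in $\bar V$, the \emph{chain} $[y]$ is the set of positions $(x,\xi)$ with $x\sqsubseteq y$. All such pieces $x$ have height $\delta_y$. A \emph{support} is a set in $V$ which is the union of at most $\mu$ sets, each contained in some chain $[y]$ and of size ${<}\delta_y$.

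\begin{definition}
A \emph{term} is a function $\tau\in V$ whose domain is a support, such that each $\tau(x,\xi)$ is a nice $\mathbb C(x^*)$-name for an instruction at $(x,\xi)$. It is \emph{pure} if each $\tau(x,\xi)$ is a $\mathbb C(x)$-name. Let $\tau^c$ be the function obtained by evaluating these names. A function in $V[c]$ is \emph{pure} if it equals $\tau^c$ for some pure $\tau$.

For a set of pieces $\mathcal X\in V$, the poset $\mathbb T(\mathcal X)\in V[c]$ consists of the functions $t=\tau^c$, where $\tau$ is a term on positions of pieces in $\mathcal X$, such that $t\rest[y]$ is pure for every chain $[y]$. It is ordered by reverse inclusion.
\end{definition}

We identify a generic filter with its union, which assigns an instruction to every position of $\mathcal X$. For partial functions $s,t$, let $s\oplus t=s\cup t\rest(\dom t\setminus\dom s)$. Longer well-ordered sums are defined in the same way, with earlier summands taking priority. A term is \emph{good} if every Cohen condition forces its value to be in $\mathbb T(\mathcal X)$. Pure terms are good.

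\begin{lemma}\label{basic}
\begin{enumerate}
\item $\mathbb T(\mathcal X)$ is closed under restrictions to sets in $V$ and under sums of length ${<}\mu$. So is the class of pure functions.
\item If $\mathcal X_0,\mathcal X_1$ are disjoint, then $\mathbb T(\mathcal X_0\cup\mathcal X_1)\cong\mathbb T(\mathcal X_0)\times\mathbb T(\mathcal X_1)$. If $g$ is generic and $t$ is a condition, then $t\oplus g$ is generic.
\item Every condition is the value of a good term.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) holds because sequences of terms of length ${<}\mu$ belong to $V$, and (2) follows from (1). For (3), suppose $d\subseteq c$ forces that the value of $\tau$ is a condition. Let $\tau'(i)$ name the result of evaluating $\tau(i)$ after overwriting the generic with $d$. Overwriting acts coordinatewise, so it takes terms to terms and pure terms to pure terms. Thus $\tau'$ is good, and $(\tau')^c=\tau^c$.
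\end{proof}

\begin{lemma}\label{cc}
Suppose $\theta>\nu$ is inaccessible and $\mathcal X_0,\dots,\mathcal X_n$ consist of pieces of size ${<}\theta$. Then $\mathbb C(u)*\prod_{l\leq n}\mathbb T(\mathcal X_l)$ is $\theta$-c.c.
\end{lemma}

\begin{proof}
Take $\theta$ many conditions, given by Cohen conditions and good terms. We may assume the Cohen conditions are pairwise compatible, and we thin out further for each $l$ in turn. A support involves at most $\mu$ heights, so we may assume that the sets of heights form a $\Delta$-system with root $R$. The part of a support with heights in $R$ has size at most $\sup R<\theta$, so we may assume that these parts form a $\Delta$-system too. There are fewer than $\theta$ terms on its root. Hence $\theta$ many of the terms agree on their common domain, and the union of two such terms is good.
\end{proof}

\subsection{Generic conditions}
Call $N\in V$ \emph{suitable} if $N\prec H_\chi$ for some large $\chi$, $|N|=\mu\subseteq N$, $N^{<\mu}\subseteq N$, and $N$ contains $\mathcal X$, $\p(u)^{\bar V}$ and the assignment of instructions. Then $N[c]\cap V=N$, and $\mathbb T(\mathcal X)\cap N[c]$ is the set
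\[\mathbb D_N=\{\tau^c:\tau\in N\text{ is a good term for }\mathcal X\}.\]
Let $S_N$ be the union of the domains of the members of $\mathbb D_N$. It is a support.

\begin{lemma}\label{rows}
If $N$ is suitable, then there are chains $\la[y_k]:k<\mu\ra$ such that:
\begin{enumerate}
\item For every chain $[y]$, there is $k$ with $S_N\cap[y]\subseteq[y_k]$.
\item $S\cap[y_k]\in N$ for every support $S\in N$ and every $k$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $\mathcal A\subseteq\p(u)^{\bar V}$ of size ${\leq}\mu$, let $\bar{\mathcal A}$ be the set of $y\in\bar V$ that are the union of their initial segments of the form $x\wedge x'$ with $x,x'\in\mathcal A$. By \eqref{cover}, $|\bar{\mathcal A}|\leq\mu$. For $y\in\p(u)^{\bar V}$, let $y_{\mathcal A}=\bigcup_{x\in\mathcal A}y\wedge x$. If $y\wedge x$ is shorter than $y\wedge x'$, then $y\wedge x=x\wedge x'$. Therefore either $y_{\mathcal A}=y\wedge x$ for some $x\in\mathcal A$, or $y_{\mathcal A}\in\bar{\mathcal A}$.

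Now let $\mathcal A=N\cap\p(u)^{\bar V}$. Let $\la y_k:k<\mu\ra$ list $\mathcal A$ together with those members of $\bar{\mathcal A}$ which are not initial segments of members of $\mathcal A$. Since $S_N\cap[y]\subseteq[y_{\mathcal A}]$, we have (1).

For (2), we may assume $y=y_k\notin\mathcal A$. If $x\in\mathcal A$, then $y\wedge x$ is a proper initial segment of $y$. As $y$ is a union of initial segments from $N$, we have $y\wedge x=z\wedge x$ for one of them, so $y\wedge x\in N$. Choose $\mathcal B\in N$ of size ${\leq}\mu$ with $S\subseteq\bigcup_{x\in\mathcal B}[x]$. Then $\mathcal B,\bar{\mathcal B}\subseteq N$, and so $y_{\mathcal B}\in N$ in either of the two cases above. Finally, $S\cap[y]=S\cap[y_{\mathcal B}]$.
\end{proof}

Let $\mathbb S$ be the set of sequences $r=\la r_k:k\leq\mu\ra$ from ${}^{<\mu}\mu$ such that $r_k=\emptyset$ whenever $\dom r_\mu\leq k<\mu$, ordered coordinatewise. It has size $\mu$ and is dense in the ${<}\mu$-support product of $\mu+1$ copies of ${}^{<\mu}\mu$. Thus each injective sequence of coordinates $\vec\beta=\la\beta_k:k\leq\mu\ra\in V$ gives an $\mathbb S$-generic filter
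\[G_{\vec\beta}=\{r\in\mathbb S:(\forall k\leq\mu)\ r_k\subseteq c_{\beta_k}\}.\]
The next lemma is the key to the construction.

\begin{lemma}\label{key}
Let $N$ be suitable and $t_0\in\mathbb D_N$. There are pieces $\la x_k:k<\mu\ra\in V$ from $\mathcal X$ and a projection $\pi:\mathbb S\to\mathbb D_N\rest t_0$ in $V[c]$ with the following property. Suppose $\vec\beta\in V$ is injective, $\beta_k$ lies over $x_k$ for each $k<\mu$, and $\beta_\mu$ lies over $x^*$ for every $x\in\mathcal X$. Then $\pi[G_{\vec\beta}]$ has a lower bound $t(\vec\beta)\in\mathbb T(\mathcal X)$.
\end{lemma}

\begin{proof}
Take $\la y_k:k<\mu\ra$ from Lemma \ref{rows}, and partition $S_N$ into the \emph{rows} $R_k=(S_N\cap[y_k])\setminus\bigcup_{l<k}[y_l]$. Let $x_k$ be the shortest piece occurring in $R_k$, or any member of $\mathcal X$ if $R_k=\emptyset$. In $V$, enumerate the good terms for $\mathcal X$ in $N$ as $\la\tau_m:m<\mu\ra$, and the pure ones as $\la\sigma_m:m<\mu\ra$. Define $\pi(r)$ row by row:
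\begin{equation}\label{formula}
\pi(r)\rest R_k=\Big(t_0\oplus\bigoplus_{\eta\in(k+1)\cap\dom r_\mu}\tau^c_{r_\mu(\eta)}\ \oplus\bigoplus_{\eta\in\dom r_k}\sigma^c_{r_k(\eta)}\Big)\rest R_k.
\end{equation}
Let $n=\dom r_\mu$. On the rows $k<n$ the first sum is already complete, and on the rows $k\geq n$ the second is empty. So extending $r$ only appends summands, and $\pi$ is order-preserving. Furthermore, the same sum is used on all rows $k\geq n$. By Lemma \ref{rows}(2) and the closure of $N$, the restriction of a term in $N$ to a row, or to the union of the rows $k\geq n$, is in $N$. Thus $\pi(r)\in\mathbb D_N$ by Lemma \ref{basic}(1).

Suppose $t=\tau_m^c$ extends $\pi(r)$. For each $k<n$, the function $t\rest R_k$ is pure and belongs to $N[c]$, so it equals some $\sigma^c_{m_k}$. Let $r'$ be obtained by appending $m$ to $r_\mu$ and $m_k$ to $r_k$ for $k<n$. Then $r'\in\mathbb S$ and $\pi(r')=t$. Hence $\pi$ is a projection.

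Given $\vec\beta$, define $t(\vec\beta)$ by \eqref{formula} with $c_{\beta_k}$ in place of $r_k$ for all $k\leq\mu$. It extends each member of $\pi[G_{\vec\beta}]$. Its domain is $S_N$, because each $c_{\beta_k}$ is onto $\mu$. Its value at $(x,\xi)\in R_k$ is computed, uniformly over $V$, from $c_{\beta_\mu}$, $c_{\beta_k}$ and $c\rest x^*$. Both coordinates lie over $x^*$, so $t(\vec\beta)$ is the value of a term.

It remains to check purity on chains. On $R_k$, the first two parts of \eqref{formula} form a sum of fewer than $\mu$ conditions restricted to one chain, which is pure. The last part is pure because $\beta_k$ lies over every piece occurring in $R_k$. So $t(\vec\beta)\rest R_k$ is pure. By Lemma \ref{rows}(1), the intersection of $S_N$ with any chain is covered by fewer than $\mu$ rows. Hence $t(\vec\beta)$ is pure on every chain.
\end{proof}

\begin{lemma}\label{proper}
Let $g$ be $\mathbb T(\mathcal X)$-generic over $V[c]$.
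\begin{enumerate}
\item Every $\mu$-sequence of ordinals in $V[c][g]$ belongs to $V[c]$.
\item If $f\in V[c][g]$ maps a set in $V$ into $V$, then there is a suitable $N$, containing any prescribed element of $V$, such that $f[N]\subseteq N$.
\end{enumerate}
\end{lemma}

\begin{proof}
Given a condition $t_0$ and a name for $f$, choose a suitable $N$ containing that name, a good term for $t_0$, and the prescribed element. Apply Lemma \ref{key}. For each dense open $D\in N[c]$, the set $\pi^{-1}[D]$ is dense in $\mathbb S$. These $\mu$ sets are all determined by a set $a$ of $\mu$ coordinates. Every piece contains $0$, so we can choose $\vec\beta$ over $\{0\}$ and outside $a$. Then $t(\vec\beta)\leq t_0$ extends a member of $D\cap N[c]$ for each such $D$. It therefore decides $f\rest N$ and forces the values into $N$. Both claims follow.
\end{proof}

\section{The ambient model}\label{ambient}

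From now on $u=\lambda\setminus\{\kappa\}$. Let $\Lambda$ be the set of cardinals $\alpha$ with $\kappa<\alpha<\lambda$ and $\alpha^{<\kappa}=\alpha$. For $\alpha\in\Lambda$, the set $u_\alpha=u\cap(\alpha+1)$ is a piece of height $\kappa$. Let $\Kt=\{u_\alpha:\alpha\in\Lambda\}$, let $\Ks$ be the set of pieces of size ${<}\kappa$, and let $\mathcal K=\Ks\cup\Kt$.

An instruction tells us how to compute an ordinal $F(x,\xi)\in x$. Let $\mathcal L_x$ be the propositional language with conjunctions of length ${<}\delta_x$ and the following atoms:
\begin{itemize}
\item ``$c_\beta(\eta)=\eta'$'', for coordinates $\beta$ over $x$ and $\eta,\eta'<\mu$;
\item ``$F(y,\eta)=\zeta$'', for positions $(y,\eta)$ with $y\subseteq x$ and $|y|<\delta_x$, and $\zeta\in y$.
\end{itemize}
A \emph{general instruction} at $(x,\xi)$ is a function $\varphi$ from a subset of $x$ of size ${<}\delta_x$ into $\mathcal L_x$. Its value is the least $\zeta$ such that $\varphi(\zeta)$ is true, or $0$ if there is none. We single out two kinds of \emph{simple instructions}:
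\begin{itemize}
\item the \emph{constants}, which return a fixed element of $x$;
\item the \emph{pointers}, which return $F(y,\xi)$ for a fixed piece $y\subseteq x$ with $|y|<\delta_x$, $\xi<\delta_y$ and $\max y=\max x$.
\end{itemize}
Pointers exist only when $x$ has a maximum, and pieces of height $\nu$ have none. Section \ref{apsection} allows only simple instructions, and Section \ref{nssection} allows general ones. The present section applies to either choice.

Let $c*g$ be $\mathbb C(u)*\mathbb T(\mathcal K)$-generic. By recursion on height, let $F(i)$ be the value of the instruction $g(i)$. Since constants are available, $F(x,\cdot)$ maps $\delta_x$ onto $x$. Let $\mathbb P=\mathbb C(u)*\mathbb T(\Ks)$, and let $G$ be its generic filter. We call $V[G][F]$ the \emph{ambient model}.

By Lemma \ref{cc}, $\mathbb P$ is $\kappa$-c.c.\ and $\mathbb C(u)*\mathbb T(\mathcal K)$ is $\lambda$-c.c. A support on $\Kt$ lies in a single chain, so all conditions in $\mathbb T(\Kt)$ are pure. Let $\mathbb U\in V$ be the poset of pure terms on $\Kt$, ordered by reverse inclusion. It is $\kappa$-closed and $\lambda$-c.c., and $\tau\mapsto\tau^c$ projects it onto $\mathbb T(\Kt)$. Thus $V[c][g]$ is contained in an extension by $\mathbb P\times\mathbb U$. Together with Lemma \ref{proper}, this shows that $\kappa$, $\lambda$ and all cardinals ${\leq}\nu$ are preserved. It also shows that $([\chi]^{<\theta})^V$ remains cofinal in $[\chi]^{<\theta}$ for $\theta\in\{\kappa,\lambda\}$ and all $\chi$.

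\subsection{Quotients}
Let $e:u\to\hat u$ be an order-preserving map in $\bar V$ which is the identity on $\kappa$ and omits $\kappa$ from its range. Renaming ordinals by $e$ carries coordinates, pieces, positions and instructions to their \emph{copies}. It preserves heights, and every instruction at a copied position is a copy. It also preserves the operation $x\mapsto x^*$ on $\Ks$. On $\Kt$ this operation is irrelevant, since conditions there are pure. Writing $e[\mathcal K]$ for the set of copied pieces, we therefore have
\[\mathbb C(\hat u)*\mathbb T(e[\mathcal K])\cong\big(\mathbb C(u)*\mathbb T(\mathcal K)\big)\times\mathbb C(\hat u\setminus e[u]).\]

For the next two propositions, let $\mathcal O$ be a set of pieces in $\hat u$ disjoint from $e[\mathcal K]$. Let $\hat c*(g\times h)$ be generic for $\mathbb C(\hat u)*(\mathbb T(e[\mathcal K])\times\mathbb T(\mathcal O))$, and let $c$ be the pullback of $\hat c$. Let $W$ be a model of ZFC with $V[c]\subseteq W\subseteq V[c][g]$.

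\begin{proposition}\label{nobranch}
For $\theta\in\{\kappa,\lambda\}$, no $\theta$-thin family in $W$ gains a branch in $W[\hat c][h]$.
\end{proposition}

\begin{proof}
Let $\mathcal O_0$ consist of the pieces in $\mathcal O$ of size ${<}\theta$, and let $\mathcal O_1$ be the rest. Factor $h$ as $h_0\times h_1$, and let $W_1=W[\hat c][h_0]$.

The Cohen forcing leading from $W$ to $W[\hat c]$ has $\nu$-c.c.\ square. The square of $\mathbb T(\mathcal O_0)$ is $\theta$-c.c.\ in $V[\hat c][g]$, and hence in $W[\hat c]$. For $\theta=\lambda$, this follows from Lemma \ref{cc}. For $\theta=\kappa$, that lemma shows that $\mathbb C(\hat u)*(\mathbb T(e[\Ks])\times\mathbb T(\mathcal O_0)^2)$ is $\kappa$-c.c., and it remains so after forcing with $\mathbb U$. Thus in $W_1$, $\theta$ is regular, the family is still $\theta$-thin, and by Lemma \ref{branch} it has no new branches.

It now suffices to show that $\mathbb T(\mathcal O_1)$ is $(\mu,\theta)$-splitting in $W_1$. Let $t_0$ be a condition and let $E\in W_1$ be a dense set of pairs below $t_0$. Choose a function that takes each pair of good terms with values below $t_0$ to a pair of good terms whose values extend these into $E$. Apply Lemma \ref{proper}(2) to $e[\mathcal K]\cup\mathcal O_0$ and this function. We get $N$, suitable for $\mathcal O_1$, such that $t_0\in\mathbb D_N$ and $E_0=E\cap\mathbb D_N^2$ is dense in $(\mathbb D_N\rest t_0)^2$. By Lemma \ref{proper}(1), $E_0\in V[\hat c]$.

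Take $\pi$ and the $x_k$ from Lemma \ref{key}. The set of pairs in $\mathbb S^2$ whose image extends a member of $E_0$ is dense, and it is determined by a set $a$ of $\mu$ coordinates. Each $x_k$ has size ${\geq}\theta$, and $\hat u\cap\theta\subseteq x^*$ for all $x\in\mathcal O_1$. So we can choose in $V$ sequences $\la\vec\beta^\alpha:\alpha<\theta\ra$ as in Lemma \ref{key}, with ranges disjoint from one another and from $a$. By mutual genericity, the conditions $t(\vec\beta^\alpha)$ are as required.
\end{proof}

\begin{proposition}\label{nofresh}
Suppose in addition that $\kappa\in\hat u$ and that no piece in $\mathcal O$ is contained in $e[u]$. Then $W[\hat c][h]$ contains no cofinal subset of $\kappa$ of order type ${<}\kappa$ whose proper initial segments all belong to $W$.
\end{proposition}

\begin{proof}
Use the notation of the previous proof with $\theta=\kappa$. Such a set cannot lie in $W_1$, where $\kappa$ is regular. So suppose that some $t_0\in\mathbb T(\mathcal O_1)$ forces over $W_1$ that $\dot b:\kappa\to2$ is new and has all proper initial segments in $W$.

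Let $E$ be the dense set of pairs below $t_0$ that disagree about some value of $\dot b$, and choose $N$, $E_0$, $\pi$ and the $x_k$ as before. Let $z\subseteq\kappa$ have size ${\leq}\mu$ and contain a point of disagreement for each pair in $E_0$. Then $z$ is bounded by some $\xi<\kappa$. The set
\[\Phi=\{(r,\zeta,\epsilon)\in\mathbb S\times z\times2:\pi(r)\Vdash\dot b(\zeta)=\epsilon\}\]
lies in $V[\hat c]$ by Lemma \ref{proper}(1), so it is determined by a set $a$ of $\mu$ coordinates. For each $s:\xi\to2$ in $W$, the set
\[D_s=\{r\in\mathbb S:(\exists\zeta)\ (r,\zeta,1-s(\zeta))\in\Phi\}\]
is dense and belongs to $W[\la\hat c_\beta:\beta\in a\ra]$.

Now choose $\vec\beta$ outside $a$, with $\beta_k$ over $x_k\setminus e[u]$ for $k<\mu$ and $\beta_\mu$ over $\{\kappa\}$. This is permitted, since $\kappa\in x^*$ for all $x\in\mathcal O_1$. None of these coordinates lies over $e[u]$, so $G_{\vec\beta}$ is generic over $W[\la\hat c_\beta:\beta\in a\ra]$ and meets every $D_s$. Hence $t(\vec\beta)\leq t_0$ forces $\dot b\rest\xi\notin W$, a contradiction.
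\end{proof}

\subsection{Extending embeddings}
Let $j:V\to M$ be either the almost-huge embedding, or an embedding witnessing that $\kappa$ is $\chi$-supercompact for some $\chi\geq\lambda$. Put $\hat u=j(u)$ and $e=j\rest u$. Then $e[\mathcal K]\subseteq j(\Ks)$. Thus a generic $\hat G=\hat c*\hat g$ for $j(\mathbb P)$ pulls back to a generic $c*g$ for $\mathbb C(u)*\mathbb T(\mathcal K)$, and $j[G]\subseteq\hat G$. Every generic $c*g$ arises in this way in a further extension. Let
\[\mathcal O=j(\Ks)\setminus e[\mathcal K].\]
In the almost-huge case, the closure of $M$ implies that $j(\mathbb P)$ is the poset $\mathbb C(\hat u)*\mathbb T(j(\Ks))$ as computed in $V$. By Lemma \ref{cc}, it is $\lambda$-c.c.\ in $V$.

Define the \emph{master term} $m$ on the positions $(j(u_\alpha),\xi)$, for $\alpha\in\Lambda$ and $\xi<\kappa$, by letting $m(j(u_\alpha),\xi)$ name the pointer to $(j[u_\alpha],\xi)$. Its restriction to any bounded set of $\alpha$ is in $j(\mathbb U)$. Suppose $\hat K\subseteq j(\mathbb U)$ is generic over $M[\hat G]$ and contains all of these restrictions. Let $\hat F$ be computed in $M$ from $\hat G$ and $\hat K$.

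\begin{lemma}\label{lift}
The map $j$ extends to an elementary $j:V[G][F]\to M[\hat G][\hat F]$. In the almost-huge case, there is a filter $\hat K\in V$ that works for every $V$-generic $\hat G$.
\end{lemma}

\begin{proof}
By induction on height, the value of $\hat F$ at the copy of a position $i$ is $j(F(i))$. For positions of $\Ks$, the copy is $j(i)$. For positions of $\Kt$, the master term points from $j(i)$ to the copy. So $\hat F(j(i))=j(F(i))$ for all $i$. An instruction at $i$ has size ${<}\kappa$ and mentions only $c$ and pieces in $\Ks$. Hence the instruction $j(g(i))$ also has value $j(F(i))$.

Suppose the ambient model satisfies $\phi(G,F,a)$, where $a\in V$. This is forced by some $(p,\tau)$ with $p\in G$, $\tau\in\mathbb U$ and $\tau^c\subseteq g$. The function $j(\tau)^{\hat c}$ consists of the pairs $(j(i),j(g(i)))$ for $i\in\dom\tau$. Overwrite the $j(\mathbb T(\Kt))$-generic given by $\hat K$ with this function. By Lemma \ref{basic}(2), the result is generic, and it contains $j(\tau)^{\hat c}$. By the previous paragraph, it yields the same $\hat F$. So $M[\hat G][\hat F]\models\phi(\hat G,\hat F,j(a))$. Every element of the ambient model is definable from $G$, $F$ and an element of $V$, and thus $j$ extends.

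The last claim is Magidor's argument \cite{Magidor}. The poset $j(\mathbb U)$ is $\lambda$-closed in $V$, and $M$ contains only $\lambda$ many of its maximal antichains. Each of these involves only pieces below $j(\alpha)$ for some $\alpha<\lambda$. Build a descending $\lambda$-sequence of terms agreeing with $m$, as follows. At step $i$, choose $\alpha>i$ such that the current term and the $i$th antichain lie below $j(\alpha)$. Add the part of $m$ below $j(\alpha)$, and then extend below $j(\alpha)$ to meet the antichain. The resulting filter is generic over $M$ and belongs to $V$, so it is generic over $M[\hat G]$.
\end{proof}

Now let $j$ witness that $\lambda$ is $\chi$-supercompact. The forcing $\mathbb C(u)*\mathbb T(\mathcal K)$ is $\lambda$-c.c.\ and contained in $V_\lambda$, so $j$ extends to $V[c][g]\to M[\hat c][\hat g]$, where $\hat c*\hat g$ extends $c*g$. In this case let $e$ be the identity, let $\mathcal O=j(\mathcal K)\setminus\mathcal K$, and let $\hat K$ be trivial.

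\begin{definition}
Let $Z$ be a restriction of $F$ in the ambient model. We call $Z$ \emph{self-sufficient} if for all of the supercompactness embeddings above,
\[j(Z)\in M[c,Z][\hat c][\hat g\rest\mathcal O][\hat K].\]
\end{definition}

The function $F$ itself is self-sufficient, since $\hat F$ is a copy of $F$ on $e[\mathcal K]$ and is computed by recursion elsewhere.

\begin{lemma}\label{itp}
Suppose $Z$ is self-sufficient and $V\subseteq W'\subseteq V[c,Z]$ is an intermediate model of ZFC. Suppose that no $\kappa$-thin or $\lambda$-thin family in $W'$ gains a branch in $V[c,Z]$. Then $\kappa$ and $\lambda$ have the super tree property in $W'$.
\end{lemma}

\begin{proof}
Let $\theta\in\{\kappa,\lambda\}$, and let $d\in W'$ be a thin list on $[\chi]^{<\theta}$ with associated family $T$. Take $j:V\to M$ with critical point $\theta$ witnessing enough supercompactness that $T\in M[c,Z]$, $j(\theta)>\chi$, and $j\rest(\chi\cup u)\in M$. Extend $j$ as above, and restrict it to $W'$. Let $b=j^{-1}[j(d)_{j[\chi]}]$. For $a\in([\chi]^{<\theta})^{W'}$, we have $j(d)_{j[\chi]}\cap j(a)\in j(T_a)=j[T_a]$. So $b$ is a branch through $T$.

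By self-sufficiency, $b\in M[c,Z][\hat c][\hat g\rest\mathcal O][\hat K]$. By Easton's Lemma, $\hat K$ adds no subsets of $\chi$. Proposition \ref{nobranch}, applied in $M$, now gives $b\in M[c,Z]$, and hence $b\in W'$. Finally, $j[\chi]$ belongs to $j(\{a:b\cap a=d_a\})$, so this set is stationary in $W'$.
\end{proof}

\section{The approachability ideal}\label{apsection}

In this section we allow only simple instructions. For $\alpha\in\Lambda$ and a limit ordinal $\delta$ with $\nu<\delta<\kappa$, define the \emph{witness}
\[w_{\alpha,\delta}=(\delta\setminus\{\nu\})\cup\{\alpha\}.\]
This is a piece of height $\nu$, and its generic function makes $\delta$ approachable. We pass to a submodel that retains, for each null set, one family of witnesses for the points of that set.

Let $j$ be the almost-huge embedding, and fix $\hat K\in V$ as in Lemma \ref{lift}. Let $\dot U$ be the $j(\mathbb P)$-name for the ultrafilter $\{Y:\kappa\in j(Y)\}$ over the ambient model. By recursion on $\alpha\in\Lambda$, we define names for sets $Y_\alpha\subseteq\kappa$. \emph{Level $\alpha$} of the function $Z$ will be the restriction of $F$ to the positions of $u_\alpha$ and of the witnesses $w_{\alpha,\delta}$ with $\delta\in Y_\alpha$.

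Let $\mathbb A_\alpha$ be the complete subalgebra generated by $c\rest(u\cap\alpha)$ and the levels of $Z$ below $\alpha$. Inductively it depends only on the forcing below $\alpha$, so it has size ${<}\lambda$. We regard it as a subalgebra of the completion of $j(\mathbb P)$. Fix a bookkeeping scheme under which every nice $\mathbb A_\beta$-name for a subset of $\kappa$, for every $\beta$, is considered at unboundedly many stages. Suppose $\dot Y$ is considered at stage $\alpha$. Let $a$ be the largest element of $\mathbb A_\alpha$ forcing $\dot Y\notin\dot U$. Let $\dot Y_\alpha$ be equal to $\dot Y$ below $a$ and empty below its complement. Thus it is forced that $Y_\alpha\notin U$.

Let $W=V[c,Z]$. By the $\lambda$-c.c., this is the extension by $\bigcup_\alpha\mathbb A_\alpha$. The function $F(u_\alpha,\cdot)$ collapses $\alpha$ to $\kappa$. For each witness index $\delta$, by density there is $\alpha$ such that the first $\nu$ positions of $u_\alpha$ all point to $w_{\alpha,\delta}$, and this collapses $\delta$ to $\nu$. So $\kappa=\nu^+$ and $\lambda=\kappa^+$ in $W$. By Lemma \ref{induced}, $\dot U$ induces a proper normal $\lambda$-saturated ideal $I\in W$.

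\begin{lemma}\label{inside}
$Z$ is self-sufficient. Moreover, for the almost-huge embedding,
\[j(W)\subseteq W[\hat c][\hat g\rest\mathcal O^-],\]
where $\mathcal O^-$ is the set of pieces in $\mathcal O$ that are not contained in $j[u]$.
\end{lemma}

\begin{proof}
In each case it is enough to find, in the indicated model, a function $F'$ with $j(Z)\subseteq F'\subseteq\hat F$. Indeed, $\hat c$ and the levels of $j(Z)$ below $\alpha$ determine the generic for the $\alpha$th algebra in $j(\la\mathbb A_\beta:\beta\in\Lambda\ra)$. That generic determines the $\alpha$th set in $j(\la Y_\beta:\beta\in\Lambda\ra)$, and then level $\alpha$ can be read from $F'$. So $j(Z)$ is recovered by an absolute recursion.

Suppose first that $j$ has critical point $\kappa$. Call a position $(x,\xi)$ \emph{outer} if $x$ has a maximum and either $\max x\notin j[u]$ or $\xi\geq\kappa$. In the latter case $\kappa\in x$, so in both cases $x\not\subseteq j[u]$. A pointer preserves $\max x$ and $\xi$, and thus leads from an outer position to an outer position. Hence $\hat F$ is computed on the outer positions from $\hat c$, $\hat g\rest\mathcal O^-$ and $\hat K$.

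The remaining positions in $\dom j(Z)$ are of three kinds:
\begin{enumerate}
\item Positions $j(i)$ for $i\in\dom Z$. Here the value is $j(Z(i))$.
\item Positions of $w_{j(\alpha),\delta}$ with $\delta>\kappa$. These pieces contain $\kappa$, so they belong to $\mathcal O^-$.
\item Positions of $w_{j(\alpha),\kappa}$ with $\kappa\in j(Y_\alpha)$. These pieces belong to $\mathcal O$.
\end{enumerate}
On a witness, all instructions are constants, so $\hat F$ is read directly from $\hat g$. This gives $F'$ in the supercompact case. For the almost-huge embedding, the third kind does not occur, since $Y_\alpha\notin U$. As $\hat K\in V$ in that case, we get the stated inclusion.

If $j$ has critical point $\lambda$, then the levels of $j(Z)$ below $\lambda$ form $Z$. Pointers from the other levels lead only to pieces with maximum ${\geq}\lambda$, which belong to $\mathcal O$.
\end{proof}

\begin{lemma}
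In $W$, $I=I[\kappa]$.
\end{lemma}

\begin{proof}
Suppose $Y\in I$. Some element of the generic filter, lying in some $\mathbb A_\beta$, forces $\dot Y\notin\dot U$. By the bookkeeping, $Y=Y_\alpha$ for some $\alpha$. For $\xi<\kappa$, let $P_\xi$ be the set of subsets of $\xi$ in $V[c\rest(\xi\cup\{\alpha\})]$. Each $P_\xi$ has size ${<}\kappa$. Enumerate $\bigcup_\xi P_\xi$ in order type $\kappa$. There is a club of $\delta$ such that all of $\bigcup_{\xi<\delta}P_\xi$ is listed before stage $\delta$.

Let $\delta>\nu$ be a point of $Y$ in this club with cofinality $\nu$. The function $f=F(w_{\alpha,\delta},\cdot)$ belongs to $W$ and maps $\nu$ onto $w_{\alpha,\delta}$. Consider those values $f(\eta)<\delta$ which exceed all earlier values below $\delta$. They form a cofinal subset of $\delta$ of order type $\nu$. Conditions are pure on chains, so each proper initial segment of this set lies in $V[c\rest w_{\alpha,\delta}]$. It has size ${\leq}\mu$, so it is bounded in $\delta$ and determined by $\mu$ coordinates. Hence it lies in $P_\xi$ for some $\xi<\delta$. This shows that $Y\cap\cof(\nu)\in I[\kappa]$, and so $Y\in I[\kappa]$ by Shelah's theorem.

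Conversely, suppose $S\in I[\kappa]\setminus I$, as witnessed by $\la a_\xi:\xi<\kappa\ra$ and $C$. Take $\hat G$ with $S\in U$. Then $\kappa\in j(S\cap C)$. So $j(W)$ contains a cofinal subset of $\kappa$, of order type at most $\nu$, whose proper initial segments are among the sets $j(a_\xi)=a_\xi\in W$. By Lemma \ref{inside}, this contradicts Proposition \ref{nofresh}.
\end{proof}

By Lemmas \ref{inside} and \ref{itp}, $\kappa$ and $\lambda$ have the super tree property in $W$. This completes the proof of Theorem \ref{mainap}.

\section{Local saturation}\label{nssection}

We now allow general instructions. We will write $V[c,F]$ as $W^*[D]$, where $W^*$ is obtained by shooting clubs and $D$ is a further club disjoint from the relevant stationary set.

Since $\mathbb P$ is $\kappa$-c.c., the Boolean values of the sentences of $\mathcal L_{u_\alpha}$ form a complete subalgebra $\mathbb B_\alpha$ of its completion, of size at most $\alpha$. The union $\mathbb B=\bigcup_{\alpha\in\Lambda}\mathbb B_\alpha$ is also complete. Let $B$ and $B_\alpha$ be the generic filters.

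A function $p\in V[B]$ is \emph{tame} if $p=\dot p^B$ for some function $\dot p\in V$, defined on a subset of $\Lambda\times\kappa$ of size ${<}\kappa$, such that each $\dot p(\alpha,\xi)$ is a $\mathbb B_\alpha$-name for an element of $u_\alpha$. Write $p_\alpha$ for the row $p(\alpha,\cdot)$, and $p\rest\alpha$ for the part consisting of the rows below $\alpha$. Let $\mathbb Q$ be the poset of tame functions under reverse inclusion. By the $\kappa$-c.c., every such name is given by an instruction, so evaluating instructions projects $\mathbb T(\Kt)$ onto $\mathbb Q$. Thus $\vec F=\la F(u_\alpha,\cdot):\alpha\in\Lambda\ra$ is $\mathbb Q$-generic, and $V[c,F]=V[B][\vec F]$.

\subsection{Shooting clubs}
Let $\alpha_0=\min\Lambda$. We define a poset $\mathbb Q^*\in V[B]$ by recursion, together with its initial parts $\mathbb Q^*_{<\alpha},\mathbb Q^*_{\leq\alpha}\in V[B_\alpha]$. For $\alpha>\alpha_0$, the definition uses a $\mathbb B_\alpha*\mathbb Q^*_{<\alpha}$-name $\dot X_\alpha$ for a subset of $\kappa$, to be chosen later. A condition is a tame function $q$ with domain $a\times(\gamma+1)$, where $\alpha_0\in a$, such that:
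\begin{enumerate}
\item $q_\alpha(0)=q_\alpha(\gamma)=0$ for all $\alpha\in a$.
\item $q_{\alpha_0}(\xi)=0$ unless $\cf^V(\xi)>\mu$.
\item For $\alpha\in a\setminus\{\alpha_0\}$, the set of zeros of $q_\alpha$ is closed, and $q\rest\alpha$ forces that $\dot X_\alpha$ contains every $\xi$ with $q_\alpha(\xi)=0\neq q_{\alpha_0}(\xi)$.
\end{enumerate}
The order is reverse inclusion. A generic $H$ gives a set $A=\{\xi:H_{\alpha_0}(\xi)\neq0\}$ and, for $\alpha>\alpha_0$, clubs $C_\alpha=H_\alpha^{-1}(0)$ with $C_\alpha\cap A\subseteq X_\alpha$.

A condition can be \emph{padded} to any larger domain of the same form. We fill the new entries in row $\alpha_0$ and in the first and last columns with $0$, and all other new entries with $1$. It follows that the maps $q\mapsto q\rest\alpha$ are projections.

Let $\mathbb U^*\in V$ be the set of functions $\dot q$ as above that are forced to give conditions, ordered by forced extension. It is $\kappa$-closed: take the union of a descending sequence, adding a last column of zeros if necessary. Suppose $\dot q\in\mathbb U^*$ and $b\in\mathbb B$ forces that $\dot q'$ is a condition extending $\dot q$. Let $b_\alpha$ be the projection of $b$ to $\mathbb B_\alpha$. Define $\dot q''$ by letting its row $\alpha$ be that of $\dot q'$ if $b_\alpha\in B_\alpha$, and that of the padded $\dot q$ otherwise. The first case occurs on an initial segment of the rows, and $b_\alpha$ already forces that the rows of $\dot q'$ up to $\alpha$ form a condition extending those of $\dot q$. So $\dot q''\leq\dot q$ in $\mathbb U^*$, and $b\Vdash\dot q''=\dot q'$.

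Thus $\mathbb B\times\mathbb U^*$ projects onto $\mathbb B*\mathbb Q^*$. By Easton's Lemma, names for sequences of fewer than $\kappa$ ordinals can be reduced to $\mathbb B$-names by extending in $\mathbb U^*$. Likewise, names over $\mathbb B_\alpha*\mathbb Q^*_{<\alpha}$ or $\mathbb B_\alpha*\mathbb Q^*_{\leq\alpha}$ can be reduced to $\mathbb B_\alpha$-names.

Let $\mathbb H$ consist of the closed bounded subsets of $\kappa\setminus A$ that contain $0$ and lie in $V[B_{\alpha_0}]$, ordered by end-extension. It adds a club $D$. The poset $\mathbb Q^**\mathbb H$ has a dense subset $\mathbb Q'$ consisting of the pairs $(q,d)$ such that $\max d$ is the last column of $q$. We regard $d$ as part of row $\alpha_0$. The remarks above apply equally to $\mathbb Q'$ and its poset of names $\mathbb U'$, where padding now also adds the new last column to $d$.

We next encode $(H,D)$ by a single sequence of functions. An \emph{$\alpha$-step from $d$} is a function $s:[d,d')\to u_\alpha$ in $V[B_\alpha]$, where $d<d'<\kappa$ and $s(d)=0$, satisfying the following:
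\begin{itemize}
\item If $\alpha=\alpha_0$, then $s(\xi)=0$ unless $\cf^V(\xi)>\mu$.
\item If $\alpha>\alpha_0$, then $d,d'\in D$, and the set of zeros of $s$ is closed in $d'$, meets $D$ only in $d$, and meets $A$ inside $X_\alpha$.
\end{itemize}
Since $\alpha^{<\kappa}=\alpha$, there are $|u_\alpha|$ many $\alpha$-steps from each admissible $d$. Fix names over $\mathbb B_\alpha*\mathbb Q'_{<\alpha}$ for bijections that code them by the elements of $u_\alpha$.

Cut $H_{\alpha_0}$ at the points of $D$, and cut each other $H_\alpha$ at the points of $C_\alpha\cap D$. This writes each row as a concatenation of $\kappa$ steps. Let $\tilde F_\alpha(\xi)$ be the code of the $\xi$th step of $H_\alpha$. Conversely, $(H,D)$ is recovered from $\tilde F$ by recursion on the rows.

\begin{lemma}\label{recode}
The map $(b,\dot p)\mapsto\|b\in\dot B\text{ and }\dot p\subseteq\tilde F\|$ is a dense embedding of $\mathbb B*\mathbb Q$ into the completion of $\mathbb B*\mathbb Q'$. The same holds for the initial parts of these posets.
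\end{lemma}

\begin{proof}
The map preserves order and incompatibility. To see that its values are nonzero, we may assume $\dom\dot p=a\times\gamma$ with $\alpha_0\in a$. We construct $\dot q\in\mathbb U'$ forcing $\dot p\subseteq\tilde F$ by recursion on $\alpha\in a$, using $\kappa$-closure at limits. At stage $\alpha$, consider the concatenation of the steps coded by $p_\alpha$. Extend the earlier rows so as to reduce it to a $\mathbb B_\alpha$-name $\dot s$, and pad them beyond all possible lengths of $\dot s$. Let row $\alpha$ be $s^\frown\la0\ra$, padded. For $\alpha=\alpha_0$, also put the cut points, including the length of $s$, into $d$. The definition of a step ensures that this is a condition.

For density, let $b\in\mathbb B$ and $\dot q^0\in\mathbb U'$. Choose a descending sequence $\dot q^n\in\mathbb U'$, with domains $a_n\times(\gamma_n+1)$ and $\gamma_n<\gamma_{n+1}$, such that for each $\alpha\in a_n$ the rows of $\dot q^{n+1}$ up to $\alpha$ do two things:
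\begin{itemize}
\item They reduce $\tilde F_\alpha\rest\gamma_n$ to a $\mathbb B_\alpha$-name.
\item They force that the first $\gamma_n$ steps of $H_\alpha$ end below $\gamma_{n+1}$.
\end{itemize}
Let $\dot q$ be the limit, with domain $a\times(\gamma+1)$, and let $\dot p$ on $a\times\gamma$ collect the reduced names. For each $\alpha\in a$, the rows of $\dot q$ up to $\alpha$ force that the steps coded by $p_\alpha$ concatenate to exactly $q_\alpha\rest\gamma$. This statement does not mention the generic row $H_\alpha$, so it is already forced by $\dot q\rest\alpha$.

Now suppose a generic satisfies $p\subseteq\tilde F$. By induction on $\alpha\in a$, we get $H_\alpha\rest\gamma=q_\alpha\rest\gamma$. Since $\gamma$ is a limit of cut points, $H_\alpha(\gamma)=0$. For $\alpha=\alpha_0$, the cut points also give the required initial segment of $D$. So the generic contains $q$, and the image of $(b,\dot p)$ lies below $(b,\dot q^0)$.
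\end{proof}

We may therefore decode $\vec F$ as a generic $(H,D)$. Let $W^*=V[B][H]$, so that $V[c,F]=W^*[D]$. The row $H_\alpha$ is computed from $B_\alpha$ and the rows of $\vec F$ up to $\alpha$, using only the names chosen up to stage $\alpha$. In $W^*$ we have $\kappa=\nu^+$, because of the pieces of height $\nu$. We also have $\lambda=\kappa^+$, because each $H_\alpha$ maps onto $u_\alpha$.

\subsection{Choosing the sets}
Let $j$ be the almost-huge embedding. A generic $\hat B\subseteq j(\mathbb B)$ determines $B$ and $\vec F$ through the copy of $\mathcal K$. The data needed to decode $H_\alpha$ are given by atoms of $\mathcal L_{j(u_\alpha)}$. Hence, by the closure of $M$, the function $j\circ H_\alpha$ has a $j(\mathbb B_\alpha)$-name in $M$.

Along with the names $\dot X_\alpha$, we choose a descending sequence of terms $\dot r_\alpha\in j(\mathbb U^*_{\leq\alpha})$. For each $\beta\leq\alpha$ in $\Lambda$, row $j(\beta)$ of $\dot r_\alpha$ will extend $j\circ H_\beta$. Begin by letting $\dot r_{\alpha_0}$ consist of the single row $(j\circ H_{\alpha_0})^\frown\la1,0\ra$. This forces $\kappa\in j(A)$.

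At a stage $\alpha>\alpha_0$, let $\dot r\in j(\mathbb U^*_{<\alpha})$ be a lower bound for the earlier terms. It exists since this poset is $\lambda$-closed in $V$. For each $q$ in the generic filter given by $H\rest\alpha$, we have $j(q)=j[q]\subseteq r$. So any generic for $j(\mathbb B*\mathbb Q^*_{<\alpha})$ containing $(1,\dot r)$ yields an extension of $j$ to $V[B][H\rest\alpha]$.

Let $\dot f_\alpha$ be a $\mathbb B_\alpha*\mathbb Q^*_{<\alpha}$-name for a function from $\kappa$ to $\kappa$, supplied by a bookkeeping scheme that lists every such name unboundedly often. Extend $\dot r$ so as to reduce $j(\dot f_\alpha)(\kappa)$ to a $j(\mathbb B_\alpha)$-name $\dot\rho_\alpha$. Let $\dot X_\alpha$ name $f_\alpha^{-1}(0)$ if the generic for $\mathbb B_\alpha*\mathbb Q^*_{<\alpha}$ contains a condition whose canonical image in $j(\mathbb B)$ forces $\dot\rho_\alpha=0$. Otherwise, let it name $\kappa$.

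In either case, every extension of $j$ obtained below $(1,\dot r)$ satisfies $\kappa\in j(X_\alpha)$, as well as $C_\alpha\cap A\subseteq X_\alpha\subseteq j(X_\alpha)$. So we obtain $\dot r_\alpha\in j(\mathbb U^*_{\leq\alpha})$ by adding to $\dot r$ the row $(j\circ H_\alpha)^\frown\la0\ra$, padded, at index $j(\alpha)$. This completes the recursion.

\begin{lemma}
In $W^*$, $A$ is stationary and $\ns_\kappa\rest A$ is $\lambda$-saturated.
\end{lemma}

\begin{proof}
By the $\lambda$-c.c., every function from $\kappa$ to $\kappa$ in $W^*$ is some $f_\alpha$. In $V[\hat B]$, let $U=\{f_\alpha^{-1}(0):\rho_\alpha=0\}$. For any finitely many $\alpha$, a single extension of $j$, in a further generic extension, satisfies $j(f_\alpha)(\kappa)=\rho_\alpha$ for all of them. It follows that $U$ is a $W^*$-normal ultrafilter containing $A$. Since $j(\mathbb B)$ is $\lambda$-c.c., Lemma \ref{induced} gives a proper normal $\lambda$-saturated ideal $I\supseteq\ns_\kappa\rest A$ in $W^*$.

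Suppose $Y=f^{-1}(0)$ is in the filter dual to $I$, and let $v$ be a condition in the generic for $\mathbb B*\mathbb Q^*$ that forces this. Choose $\alpha$ such that $\dot f_\alpha=\dot f$ and $v\in\mathbb B_\alpha*\mathbb Q^*_{<\alpha}$. The image of $v$ forces $\dot\rho_\alpha=0$. Thus $X_\alpha=Y$ and $C_\alpha\cap A\subseteq Y$. Hence $I=\ns_\kappa\rest A$.
\end{proof}

\subsection{The final model}
It remains to check that $D$ adds no branches.

\begin{lemma}\label{thread}
In $W^*$, the poset $\mathbb H$ is $(\mu,\kappa)$-splitting.
\end{lemma}

\begin{proof}
The poset belongs to $V'=V[B_{\alpha_0}][H_{\alpha_0}]$, which contains $c\rest\kappa$. It is $\nu$-closed in $V'$. Indeed, a $\mu$-sequence of conditions in $V'$ lies in $V[B_{\alpha_0}]$. By Lemma \ref{proper}, a new supremum of such a sequence has cofinality ${\leq}\mu$ in $V$, so it is not in $A$.

Let $p\in\mathbb H$, and let $E\in W^*$ be a dense set of pairs below $p$. Enumerate $\mathbb H\rest p$ by ordinals in $V'$. By Lemma \ref{proper}(2), there is a suitable $N$ such that the set $\mathbb D\in V'$ of conditions with index in $N$ contains $p$, is $\mu$-closed, and has $E_0=E\cap\mathbb D^2$ dense in $\mathbb D^2$.

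In $V'$, list $\mathbb D$ in order type $\mu$ and define a projection $\pi:{}^{<\mu}\mu\to\mathbb D$ as follows. Let $\pi(\emptyset)=p$. Let $\pi(r^\frown\la m\ra)$ be the $m$th condition if this extends $\pi(r)$, and $\pi(r)$ otherwise. At limit lengths, take lower bounds.

The set of pairs whose images extend a member of $E_0$ is dense. By Lemma \ref{proper}(1) it lies in $V[c]$, so it is determined by a set $a$ of $\mu$ coordinates. For each coordinate $\beta\notin a$ over $\kappa$, the sequence $\la\pi(c_\beta\rest\eta):\eta<\mu\ra$ belongs to $V'$, so it has a lower bound $p_\beta$. By mutual genericity, any two of these $\kappa$ many conditions form a pair extending a member of $E_0$.
\end{proof}

By Lemmas \ref{thread} and \ref{branch}, no $\kappa$-thin family in $W^*$ gains a branch in $W^*[D]=V[c,F]$. The same holds for $\lambda$-thin families, since $|\mathbb H|<\lambda$. As $F$ is self-sufficient, Lemma \ref{itp} shows that $\kappa$ and $\lambda$ have the super tree property in $W^*$. This proves Theorem \ref{mainns}.

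\end{document}
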